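# Affine plane curves of given first Betti number

Claude

*Autonomous unpublished manuscript*

**Table of contents**

§1. Introduction
§2. Pencils of type $\mathbf C$ and $\mathbf C^*$ and standard maps
§3. An inequality for adjoint divisors
§4. A pencil of small degree
§5. The normal form of a plane curve
§6. Plane embeddings of a smooth curve

## §1. Introduction

An irreducible algebraic curve $C\subset\mathbf C^2$ has the homotopy type of a bouquet of $b$ circles. If $b=0$, it is given by $x^p=y^q$ in suitable coordinates, by the theorems of Abhyankar–Moh–Suzuki [1,23] and Lin–Zaidenberg [14]. A'Campo and Oka [2] derived the smooth case from the Tschirnhausen tower at infinity, and went on to smooth curves of genus at most three with one place at infinity (see also [16,25]).

With several places at infinity the approximate roots no longer control the curve, and automorphisms no longer suffice to bound its degree. Already for $b=1$ there are long lists of infinite series. They were found by Borodzik and Żołądek [6] under a regularity hypothesis and, for embeddings of $\mathbf C^*$, by Cassou-Noguès, Koras and Russell [8] (see also [12]). For arbitrary $b$, the closest result we know is that of Orevkov and Zaidenberg [17], which bounds the degree in terms of the Euler characteristic and the largest multiplicity.

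We show that all curves with a given $b$, with arbitrary singularities and any number of places at infinity, arise from curves of bounded degree by two explicit constructions. The main results are as follows; the implied constants are absolute.

- There is a pencil of curves isomorphic to $\mathbf C$ or $\mathbf C^*$ whose general member meets $C$ in $O(b+1)$ points (Theorem (4.1)).
- After an automorphism of the plane, one of the birational maps
$$(x,\ A(x)y+B(x)),\qquad \big(x^pv^q,\ A(x^pv^q)\,x^rv^s\big),\quad v=x^ly+P(x),$$
carries $C$ to a curve of degree $O(b+1)$. The zeros and poles of $A$ and the poles of $B$ lie at $O(b+1)$ points (Theorem (5.3)).
- If $C$ is smooth, it is isomorphic to a closed plane curve of degree $O((b+1)^9)$ (Theorem (6.1)).

The second statement characterizes the families of curves with bounded $b$ (Corollary (5.4)). In this sense the curves with a given $b$ form finitely many series. The linear order in the first two statements is optimal (Example (5.5)). The third bears on the question of which smooth affine curves embed in the plane [22]: the property is constructible in moduli and decidable (Corollary (6.4)).

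We do not compute the constants, so the results do not replace the exact lists for $b\le1$. The exponent $9$ is not claimed to be optimal.

Three ideas in the proofs come from earlier work. Varying the coefficient of a curve in a Bogomolov–Miyaoka–Yau inequality follows Miyaoka [15] and Sabatino [20]. Minimal models with a fractional boundary were applied to plane curves by Palka [19]. The estimate for differences of conjugates in §5 is a function field form of Győry's method for discriminant equations [9].

## §2. Pencils of type $\mathbf C$ and $\mathbf C^*$ and standard maps

**(2.1) Notation.** Throughout, $C\subset\mathbf C^2$ is a reduced irreducible curve and $R$ is its smooth projective model. Let $g$ be the genus and $k$ the number of places at infinity. Let $\delta$ be the sum, over the points of $C$, of the number of branches minus one. Then
$$b=b_1(C)=2g+k-1+\delta,\qquad \chi(\mathbf C^2-C)=b. \tag{2.1.1}$$
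For a rational function $h$, we write $\deg_Ch$ for the degree of $h:R\to\mathbf P^1$; it is zero if this map is constant. The word *bounded* and the symbol $O(\cdot)$ refer to constants independent of $C$.

A rational function $h$ on $\mathbf C^2$ is a *pencil of type* $\mathbf C$ (resp. $\mathbf C^*$) if its general fibre, with the base points removed, is isomorphic to $\mathbf C$ (resp. $\mathbf C^*$).

**Theorem (2.2) (Saito, Suzuki [21,23,24]; see also [7, §3]).** *Up to a polynomial automorphism of $\mathbf C^2$ and a Möbius transformation of the values, a pencil of type $\mathbf C$ is $h=x$, and a pencil of type $\mathbf C^*$ is*
$$h=x^pv^q,\qquad v=x^ly+P(x).$$
*Here $p,q$ are coprime non-zero integers, and either $l=0$ and $P=0$, or $\deg P<l$ and $P(0)\ne0$.*

We call these two cases type I and type II. In type I put $z=y$ and $\Omega=\{x\ne0\}$. In type II put $z=x^rv^s$ with $ps-qr=1$, and $\Omega=\{xv\ne0\}$. Then $(h,z)$ identifies $\Omega$ with $\mathbf C^*\times\mathbf C$ or $\mathbf C^{*2}$ respectively.

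**Definition (2.3).** A *standard map* is a birational map $(h,w)$ of the plane which, in suitable polynomial coordinates, has the form
$$w=A(h)z+B(h)\quad\text{(type I)},\qquad w=A(h)z\quad\text{(type II)},$$
with rational functions $A\neq0$ and $B$. Its *special values* are the finite zeros and poles of $A$ and the finite poles of $B$.

**Example (2.4).** The sporadic embeddings of $\mathbf C^*$ in [6,12] include the series
$$x=t^{2j}(t^2+t+\tfrac12),\qquad y=t^{-2j-4}(t^2-t+\tfrac12).$$
Here $h=xy=1+1/(4t^4)$ has degree $4$ for every $j$. Multiplying $z=y$ by a power of $h-1$ reduces $j$ to $0$ or $1$.

## §3. An inequality for adjoint divisors

Blow up $\mathbf P^2$ over the line at infinity $L_\infty$ and over $\operatorname{Sing}C$ until the reduced total transform of $L_\infty\cup\bar C$ has simple normal crossings. Call the surface $S$ and write this divisor as $\Delta+R$, where $R$ is the strict transform of $\bar C$. Then $S-\Delta=\mathbf C^2-\operatorname{Sing}C$, and the components of $\Delta$ form a basis of $\operatorname{Pic}S$. Put $K=K_S$.

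We use the logarithmic Bogomolov–Miyaoka–Yau inequality in the following form ([13]; see [18, §2]). *If $U$ is a smooth affine surface of log general type, the positive part of its log canonical divisor has self-intersection at most $3\chi(U)$.* By (2.1.1), whenever $K+\Delta+R$ is pseudo-effective, its positive part has self-intersection at most $3b$.

**Proposition (3.1).** *Let $0<t<1$. Assume that $K+\Delta+tR\equiv Q+G$, where $Q$ is nef and $G$ is an effective $\mathbf R$-divisor not containing $R$. Then*
$$Q\cdot R\le\frac{3b}{1-t}+2 .$$

*Proof.* For $t\le\theta\le1$ let $K+\Delta+\theta R=P_\theta+N_\theta$ be the Zariski decomposition, and put $d(\theta)=P_\theta\cdot R\geq 0$. Since $N_t\le G$, we have $Q\cdot R\le d(t)$. We may assume $d_0:=d(t)>0$.

We have $N_\theta\le N_t+(\theta-t)R$, so only finitely many supports occur among the $N_\theta$. Each support gives a candidate for the decomposition which is affine in $\theta$ and valid on a closed interval. Thus $P_\theta$ is continuous and piecewise affine.

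In the interior of a piece, the minimal model program for $(S,\Delta+\theta R)$ contracts $\operatorname{Supp}N_\theta$ and ends on a fixed surface $Y$. The divisor $P_\theta$ is the pull-back of $K_Y+\Delta_Y+\theta R_Y$. Hence
$$\frac{d}{d\theta}P_\theta^2=2d(\theta),\qquad d'(\theta)=R_Y^2 .$$

Where $d(\theta)>0$, the curve $R$ is not contracted. Adjunction on the minimal resolution of $Y$ gives $(K_Y+R_Y)\cdot R_Y\ge-2$, and therefore
$$d(\theta)=(K_Y+\Delta_Y+R_Y)\cdot R_Y-(1-\theta)R_Y^2\ge-2-(1-\theta)d'(\theta).$$
So $(d(\theta)+2)/(1-\theta)$ is non-decreasing as long as $d(\theta)>0$. It follows that
$$d(\theta)\ge(d_0+2)\frac{1-\theta}{1-t}-2$$
until the right side vanishes, that is, on an interval of length $(1-t)d_0/(d_0+2)$. Integrating,
$$3b\ge P_1^2\ge(1-t)\frac{d_0^2}{d_0+2}\ge(1-t)(d_0-2).\qquad\text{Q.E.D.}$$

## §4. A pencil of small degree

**Theorem (4.1).** *For every irreducible curve $C\subset\mathbf C^2$ there is a pencil $h$ of type $\mathbf C$ or $\mathbf C^*$ with $\deg_Ch=O(b+1)$.*

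### A. Preparations

We write $\bar\kappa$ for the logarithmic Kodaira dimension and "lc" for log canonical.

**Lemma (4.2).** *There is a rational number $a$ with $2/3<a<1$ and the following property. Let $Z$ be a $\mathbf Q$-factorial projective surface of Picard number one. Let $D$ be a reduced divisor such that $(Z,aD)$ is lc and $-(K_Z+aD)$ is nef. Then $\bar\kappa(W)\le0$ for every smooth open set $W$ obtained from $Z-D$ by removing finitely many points.*

*Proof.* By the ascending chain condition for lc thresholds [10, Theorem 1.1], the pair $(Z,D)$ is lc if $a$ is close to $1$. If $K_Z+D$ were ample, we would have $K_Z+a'D\equiv0$ for some $a\le a'<1$. By the global ascending chain condition [10, Theorem 1.5], such numbers $a'$ cannot increase to $1$.

So $-(K_Z+D)$ is nef when $a$ is close to $1$. A logarithmic $j$-canonical form on $W$ is a section of $j(K_Z+D)$, and the assertion follows. Q.E.D.

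We fix $a$ once and for all and put $\varepsilon=1-a$.

**Lemma (4.3).** *Let $W\subset\mathbf C^2$ be Zariski open with $\bar\kappa(W)\le0$, and let $u$ be a non-constant unit on $W$. Then $u=\rho(h)$ for a rational function $\rho$ and a pencil $h$ of type $\mathbf C$ or $\mathbf C^*$.*

*Proof.* By Stein factorization and Lüroth's theorem, $u=\rho(h)$ with $h$ having irreducible general fibre. The function $h$ is a morphism from $W$ to $T=\rho^{-1}(\mathbf C^*)$, and $\bar\kappa(T)\ge0$.

For its general fibre $F$, Kawamata's addition theorem [11] gives $\bar\kappa(W)\ge\bar\kappa(F)+\bar\kappa(T)$. So $F$ is $\mathbf C$ or $\mathbf C^*$. The general fibre of $h$ in the plane is a smooth affine curve containing $F$, hence is again $\mathbf C$ or $\mathbf C^*$. Q.E.D.

We also need two theorems of Birkar, stated here for surfaces. When $T$ is a point, the first goes back to Alexeev [3].

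**(4.4.A)** ([5, Theorem 1.3]) *Consider the projective $\varepsilon$-lc surface pairs $(Z,\Theta)$ with a contraction $Z\to T$, where $T$ is a point or $\mathbf P^1$. Assume that $-K_Z$ is ample over $T$, and that $K_Z+\Theta$ is $\mathbf R$-linearly equivalent to the pull-back of a divisor of degree less than $2$. Let $D$ be the union of the components of $\Theta$ with coefficient at least $1/2$. Then the couples $(Z,D)$ form a bounded family.*

**(4.4.B)** ([4, Theorem 1.8]) *Given $\varepsilon$ and $N$, there is $\eta>0$ with the following property. Let $(Z,\Theta)$ be a projective $\varepsilon$-lc surface pair, $H$ a very ample divisor with $H^2\le N$, and $D$ an effective $\mathbf Q$-Cartier divisor. If $H-\Theta$ and $H-D$ are pseudo-effective, then $(Z,\Theta+\eta D)$ is lc.*

### B. The Mori fibre space

We begin the proof of Theorem (4.1). Suppose first that $K+a(\Delta+R)$ is not pseudo-effective. Its minimal model program $\pi:S\to Z$ ends with a Mori fibre space $Z\to T$.

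If $T=\mathbf P^1$, a general fibre $F$ satisfies $a(\Delta+R)\cdot F<2$, so $(\Delta+R)\cdot F\le2$. The fibration is then a pencil of type $\mathbf C$ or $\mathbf C^*$, of degree at most $2$ on $C$.

If $T$ is a point, Lemma (4.2) applies to $W=S-(\Delta\cup R\cup\operatorname{Exc}\pi)$. The equation of $C$ is a unit on $W$, so Lemma (4.3) gives a pencil which is constant on $C$.

From now on assume that $K+a(\Delta+R)$ is pseudo-effective. Let $t$ be the least number for which
$$L=K+a\Delta+tR$$
is pseudo-effective. Intersecting with a general line shows that $0<t\le a$.

Run the minimal model program for $L$ until $L$ becomes nef. Its steps are also negative for $K+a\Delta+\theta R$ with $\theta$ near $t$. So on the resulting surface this divisor is still not pseudo-effective for $\theta<t$. Next run the program for $K+a\Delta$ with scaling of $R$. The nef threshold equals $t$ at every step, so every contraction is $L$-trivial.

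We obtain $\pi:S\to Z$ and a Mori fibre space $Z\to T$ for $K_Z+a\Delta_Z$. Put $\Theta=a\Delta_Z+tR_Z$. The pair $(Z,\Theta)$ is $\varepsilon$-lc, and
$$K_Z+\Theta\equiv\lambda F,\qquad\lambda\ge0.$$
Here $F$ is a general fibre; we put $F=0$ and $\lambda=0$ if $T$ is a point. In particular $R_Z$ is ample over $T$, so $R$ is not contracted.

For a curve $E\subset S$, let $\alpha_E$ be its log discrepancy with respect to $(Z,\Theta)$. Let $\mathcal E$ be the set of $\pi$-exceptional curves not contained in $\Delta$. All steps were $L$-non-positive, so $\alpha_E\ge\varepsilon$ for $E\subset\Delta$ and $\alpha_E\ge1$ for $E\in\mathcal E$. By the definition of $\alpha_E$,
$$K+\Delta+tR\equiv\lambda\pi^*F+\sum_{E\subset\Delta}\alpha_EE+\sum_{E\in\mathcal E}(\alpha_E-1)E. \tag{4.5}$$

If $T=\mathbf P^1$, then $a\Delta_Z\cdot F<2$. So the fibration is a pencil of type $\mathbf C$ or $\mathbf C^*$, of degree $F\cdot R_Z$ on $C$. If moreover $\lambda\ge1$, Proposition (3.1) with $Q=\pi^*F$ finishes the proof. We therefore assume $\lambda<1$.

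### C. The degree of $R_Z$

Numerical and $\mathbf R$-linear equivalence agree on $Z$, as one sees by pulling back to the rational surface $S$. We apply (4.4.A) to $(Z,\Theta+\frac12F)$ and find that $(Z,\Delta_Z+F)$ lies in a bounded family.

Let $\Delta_1,\dots,\Delta_\nu$ be the components of $\Delta_Z$. After stratification the family has a simultaneous log resolution, and we obtain the following facts.

1. There is a very ample divisor $H$ such that $H^2$, $H\cdot K_Z$, $H\cdot\Delta_Z$ and $H\cdot F$ are bounded. In particular $\nu$ is bounded.
2. The divisors $m\Delta_j$ are Cartier for a bounded $m$, and the numbers $\Delta_i\cdot\Delta_j$ lie in a fixed finite set.
3. The weighted dual graph of the total transform of $\Delta_Z$ on the minimal log resolution lies in a fixed finite set.

An irreducible curve $\Gamma\subset Z$ of degree $e=H\cdot\Gamma$ lies on a hypersurface of degree $e$, namely a general cone over $\Gamma$. This cone can be chosen not to contain any other given curve. Therefore $eH-\Gamma$ is pseudo-effective, and
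$$\Gamma\cdot R_Z\le(H\cdot\Gamma)(H\cdot R_Z)\qquad\text{if }\Gamma\ne R_Z. \tag{4.6}$$

The degree $H\cdot\Theta=H\cdot(\lambda F-K_Z)$ is bounded, so (4.4.B) applies to a bounded multiple of $H$. It gives an absolute constant $\eta>0$ with
$$\alpha_E\ge\eta\operatorname{ord}_E\pi^*\Delta_Z\qquad\text{for every }E. \tag{4.7}$$

**Assertion (4.8).** $H\cdot R_Z=O(b+1)$.

*Proof.* Let $\mathcal E'=\{E\in\mathcal E;\ \alpha_E<2\}$. Consider the linear equations in unknowns $c_1,\dots,c_\nu$:
$$\sum_jc_j\,\Delta_j\cdot\Delta_i=H\cdot\Delta_i\quad(1\le i\le\nu),\qquad\sum_jc_j\operatorname{ord}_E\pi^*\Delta_j=0\quad(E\in\mathcal E').$$
This system has a solution. Indeed, $\pi^*H$ is linearly equivalent to a divisor $G_0$ supported on $\Delta$. We have $G_0=\pi^*\pi_*G_0$, so the coefficients of $\pi_*G_0$ solve the system.

By (4.7), the numbers $\operatorname{ord}_E\pi^*\Delta_j$ for $E\in\mathcal E'$ lie in $\frac1m\mathbf Z\cap[0,2/\eta]$. Thus only finitely many different systems occur, and there is a solution with all $|c_j|\le N$, for an absolute constant $N$.

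Put $G_1=\pi^*\sum c_j\Delta_j$. The $\Delta_j$ span the numerical classes of $Z$, so $G_1\equiv\pi^*H$. The divisor $\frac{\eta}{2N}G_1$ is supported on $\Delta$ and the curves of $\mathcal E$. Its coefficient along any $E$ is at most $\alpha_E/2$ by (4.7), and is zero for $E\in\mathcal E'$. For $E\in\mathcal E-\mathcal E'$ we have $\alpha_E/2\le\alpha_E-1$.

So subtracting $\frac{\eta}{2N}G_1$ from the right side of (4.5) leaves an effective divisor not containing $R$. Proposition (3.1) gives
$$\frac{\eta}{2N}H\cdot R_Z\le\frac{3b}{\varepsilon}+2.\qquad\text{Q.E.D.}$$

### D. End of the proof

By (4.6) and (4.8), the numbers $F\cdot R_Z$ and $\Delta_j\cdot R_Z$ are $O(b+1)$. This settles the case $T=\mathbf P^1$. Let $T$ be a point.

Suppose $\nu\ge2$. The Cartier divisor $m(H\cdot\Delta_2)\Delta_1-m(H\cdot\Delta_1)\Delta_2$ is numerically trivial. It is therefore the divisor of a rational function $u$, and
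$$\deg_Cu\le m(H\cdot\Delta_1)(\Delta_2\cdot R_Z)=O(b+1).$$
The function $u$ is a unit on $W=S-(\Delta\cup\operatorname{Exc}\pi)\subset\mathbf C^2$, and $\bar\kappa(W)\le0$ by Lemma (4.2). Lemma (4.3) gives a pencil $h$ with $\deg_Ch\le\deg_Cu$.

Suppose $\nu=1$. The Picard number of $Z$ is $\nu-\#\mathcal E$, so $\mathcal E$ is empty. The part of $\Delta$ over $L_\infty$ supports the pull-back of a line and cannot be wholly contracted. Hence the exceptional curves over $\operatorname{Sing}C$ are all contracted, and $Z-\Delta_Z=\mathbf C^2$.

The minimal log resolution of $(Z,\Delta_Z)$ is thus a normal crossing completion of $\mathbf C^2$. It is joined to $(\mathbf P^2,L_\infty)$ by blowing up and down in the boundary. For each of the finitely many weighted graphs, fix one such sequence of operations.

The sequence can be performed on any completion of $\mathbf C^2$ with that graph. The result is a completion by a smooth rational curve of self-intersection one, which is a projective plane with a line. Let $x$ be a general affine linear form on this plane. It is a coordinate of $\mathbf C^2$, and its pole order along $\Delta_1$ depends only on the fixed sequence. Hence
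$$\deg_Cx=O(\Delta_1\cdot R_Z)=O(b+1).$$
This completes the proof of Theorem (4.1). Q.E.D.

## §5. The normal form of a plane curve

Let $h,z,\Omega$ be as in §2, and assume $n=\deg_Ch\ge1$. Call a point of $R$ *good* if $h$ is unramified there and it maps to a unibranch point of $C\cap\Omega$. Distinct good points in one fibre of $h$ have distinct values of $z$.

For $c\in\mathbf P^1$, let $n-m_c$ be the number of good points over $c$, and put $M=\sum_cm_c$. A point which is not good is of one of the following kinds: ramified; a place at infinity; on a singularity with several branches; a zero or pole of $h$; or the single branch through the origin. By the Hurwitz formula and (2.1.1),
$$M\le2(2g-2+2n)+k+2\delta+2n+1\le2b+6n .$$
We call $c$ *heavy* if $m_c>n/4$. There are at most $4M/n\le 8b+24$ heavy values, among them $0$ and $\infty$.

Let $\tau$ be a local parameter at $c$. Let $z_1,\dots,z_n$ be the conjugates of $z$ in the field of Puiseux series in $\tau$, with $\operatorname{val}\tau=1$. We call them the *roots at* $c$. The good points give $n-m_c$ roots in $\mathbf C[[\tau]]$ with distinct constant terms, which are non-zero in type II.

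Write $\mu^+=\max(\mu,0)$ and define, summing over distinct indices,
$$T_c=\sum_{i,j,j'}\Big(\operatorname{val}\frac{z_i-z_j}{z_i-z_{j'}}\Big)^+\quad\text{(type I)},\qquad T_c=\sum_{i,j}\Big(\operatorname{val}\frac{z_i}{z_j}\Big)^+\quad\text{(type II)}.$$

**Lemma (5.1).** *We have $\sum_cT_c\le3n^2M$ in type I and $\sum_cT_c\le2nM$ in type II.*

*Proof.* Let $e=3$ in type I and $e=2$ in type II. Let $Y$ be the curve of ordered $e$-tuples of distinct good points in a common fibre. It is étale over $\mathbf C^*$, and its fibre over $c$ has at most $e\,m_cn^{e-1}$ fewer points than the general fibre. So every component of $Y$ has $\chi\le0$, and $-\chi(Y)\le e\,n^{e-1}M$.

The quotient in the definition of $T_c$ is a morphism $Y\to\mathbf P^1-\{0,1,\infty\}$. By the Hurwitz formula its degree on each component is at most $-\chi$ of that component. Finally, $\sum T_c$ is its number of zeros on the smooth completion of $Y$. Q.E.D.

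**Proposition (5.2).** *There is a standard map $(h,w)$ with $\deg_Cw\le44M$, all of whose special values are heavy.*

*Proof.* **Type II.** Let $\mu_c$ be a median of the numbers $\operatorname{val}z_i$. A median minimizes the sum of distances, so $\sum_i|\operatorname{val}z_i-\mu_c|\le2T_c/n$.

Let $a_c$ be an integer nearest to $\mu_c$. If $m_c<n/2$, then $\mu_c=a_c=0$. Otherwise the rounding costs at most $n/2\le m_c$. Lemma (5.1) gives
$$\sum_c\sum_i|\operatorname{val}z_i-a_c|\le5M .$$
Since $\sum_c\sum_i\operatorname{val}z_i=0$, we also have $n|\sum_ca_c|\le5M$. Put $w=z\prod_{c\in\mathbf C}(h-c)^{-a_c}$. Its zeros and poles on $R$ number at most $10M$ in total, so $\deg_Cw\le5M$.

**Type I.** If $n=1$, then $y=B(x)$ on $C$, and we take $w=y-B(x)$. Assume $n\ge2$.

A *disc of exponent* $\mu$ is a set $\{\operatorname{val}(z-\beta)\ge\mu\}$ of Puiseux series. The discs containing more than $n/2$ roots are nested, and each contains at least two roots. So there is a smallest one, of exponent $\mu_c$ say. It is Galois invariant and contains the mean of its roots. We may therefore take its centre $\beta_c$ in $\mathbf C((\tau))$. Put $a_c=\lfloor\mu_c\rfloor$.

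If $c$ is not heavy, a disc strictly inside $\{\operatorname{val}z\ge0\}$ contains at most $m_c+1\le n/2$ roots. In that case $\mu_c=0$ and we take $\beta_c=0$.

We claim that
$$\Pi_c:=\sum_i\big(a_c-\operatorname{val}(z_i-\beta_c)\big)^+\le\frac{8T_c}{n^2}, \tag{5.2.1}$$
$$\Lambda_c:=\sum_{i\ne j}\big(\operatorname{val}(z_i-z_j)-a_c\big)^+\le\frac{2T_c}{n}+4nm_c. \tag{5.2.2}$$

For (5.2.1), let $z_{j'}$ lie outside the disc. There are at least $n^2/8$ ordered pairs $z_i\neq z_j$ inside it. Each triple $(i,j,j')$ contributes at least $\mu_c-\operatorname{val}(z_{j'}-\beta_c)$ to $T_c$.

For (5.2.2), fix $i$. By the minimality of the disc, at least $n/2$ roots $z_{j'}$ satisfy $\operatorname{val}(z_i-z_{j'})\le\mu_c$. Hence
$$T_c\ge\frac n2\sum_{i\ne j}\big(\operatorname{val}(z_i-z_j)-\mu_c\big)^+ .$$
Replacing $\mu_c$ by $a_c$ in this sum costs nothing unless $c$ is heavy, and then at most $n^2\le4nm_c$. This proves the claim.

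By the Chinese remainder theorem, there is $B_0\in\mathbf C(x)$ with $\operatorname{val}(B_0-\beta_c)\ge a_c$ at every finite $c$. Put
$$w_0=(y-B_0)\prod_{c\in\mathbf C}(x-c)^{-a_c}.$$
Over a finite $c$, the function $w_0$ has at most $\Pi_c$ poles.

At $c=\infty$, define $\beta_\infty,a_\infty,\Pi_\infty,\Lambda_\infty$ using $w_0$ in place of $z$. This does not change $T_\infty$. Lemma (5.1) now gives $\sum\Pi_c\le24M$ and $\sum\Lambda_c\le10nM$.

The discriminant of $w_0$ over $\mathbf C(x)$ has as many zeros as poles. Hence
$$0\le\sum_c\Lambda_c+n(n-1)a_\infty,$$
so $-na_\infty\le20M$. Let $w$ be $w_0$ minus the polynomial part of $\beta_\infty$. Over $\infty$ it has at most $\Pi_\infty+n(-a_\infty)^+$ poles. Thus $\deg_Cw\le44M$. Q.E.D.

**Theorem (5.3).** *Let $C\subset\mathbf C^2$ be an irreducible curve with first Betti number $b$. There is a standard map with at most $8b+24$ special values which is an isomorphism near a general point of $C$ and carries $C$ to a curve of degree $O(b+1)$.*

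*Proof.* Take $h$ from Theorem (4.1) and normalize it by Theorem (2.2). If $n=\deg_Ch\ge1$, apply Proposition (5.2). The image of $C$ has degree at most
$$n+\deg_Cw\le88b+265n=O(b+1).$$
If $n=0$, then $C$ is a component of a fibre of $h$. One of the maps $(x,y)$, $(x,v)$, $(h,z)$ carries it to a line. Q.E.D.

**Corollary (5.4).** *The first Betti numbers of a set of irreducible plane curves are bounded if and only if the curves are obtained from curves of bounded degree by inverses of standard maps with a bounded number of special values.*

*Proof.* One implication is Theorem (5.3). For the other, suppose that $(h,w)$ has $\sigma$ special values and carries $C$ to a curve of degree $d$. If $h$ is constant on $C$, then $b\le1$.

Otherwise, let $C^\circ$ be the part of $C\cap\Omega$ outside the special fibres. It is isomorphic to an open subset of the image, and it has at most $(\sigma+4)d$ places at infinity. By (2.1.1) and the genus formula,
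$$b\le b_1(C^\circ)\le d^2+(\sigma+4)d.\qquad\text{Q.E.D.}$$

**Example (5.5).** Let $C=\{(y^2-x^3)^j=x\}$. The functions $u=y^2-x^3$ and $y$ identify $C$ with the smooth curve $y^2=u+u^{3j}$. So $b=3j-1$.

The closure of $C$ has degree $3j$, and its only point at infinity has multiplicity $j$. Therefore $jK+R$ is linearly equivalent to an effective divisor on every blow-up of $\mathbf P^2$. Intersecting with a nef class gives two conclusions:

- every pencil of rational curves has degree at least $2j=\frac23(b+1)$ on $C$;
- every Cremona image of $C$ has degree at least $3j=b+1$.

So the linear order in Theorems (4.1) and (5.3) cannot be improved.

## §6. Plane embeddings of a smooth curve

A standard map may create singular points on $C$, or add and remove points. We now show that a smooth curve can be simplified without changing its isomorphism class.

**Theorem (6.1).** *Let $C\subset\mathbf C^2$ be a smooth irreducible curve with first Betti number $b$.*

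(1) *$C$ is isomorphic to a closed plane curve of degree $O((b+1)^9)$.*

(2) *If $\mathbf C^2-C$ contains no closed irreducible curve with $\chi\ge0$, then an automorphism of $\mathbf C^2$ carries $C$ to such a curve.*

We first treat curves on which one coordinate has small degree.

**Lemma (6.2).** *If $C$ is smooth and $\deg_Cx=n$, then $C$ has a closed embedding $(x,y')$ of degree $O((b+n+1)^3)$.*

*Proof.* If $n=0$, then $C$ is a line. If $n=1$, then $x$ identifies $C$ with $\mathbf C-\{c_1,\dots,c_b\}$, and we take $y'=\prod(x-c_i)^{-1}$.

Let $n\ge2$. Take $w$ from Proposition (5.2) for $h=x$, and put $d=\deg_Cw=O(b+n)$. Write $w_1,\dots,w_n$ for its roots at $c\in\mathbf C$. Let $\kappa_c\geq 0$ be the least integer such that
$$\operatorname{val}w_i\ge-\kappa_c,\qquad|\operatorname{val}(w_i-w_j)|\le\kappa_c\quad(i\ne j).$$
Summed over $\mathbf P^1$, the differences $w_i-w_j$ have at most $2nd$ poles, and equally many zeros. Also $\kappa_c=0$ if $m_c=0$. Hence $\sum\kappa_c\le5nd+M$.

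Let $\ell_c$ be the number of roots at $c$ which belong to points of $C$. We choose a disc $\{\operatorname{val}(w-\beta_c)\ge a_c\}$, with $a_c\in\mathbf Z$ and $\beta_c\in\mathbf C((\tau))$, which contains exactly these roots.

- If $\ell_c\ge2$, take the image of the disc $\{\operatorname{val}y\ge0\}$. As $C$ is smooth, two roots in it satisfy $0\le\operatorname{val}(y_i-y_j)<1$. Thus $a_c=\lfloor\operatorname{val}(w_i-w_j)\rfloor$.
- If $\ell_c=1$, take the root itself for $\beta_c$, and $a_c=\kappa_c+1$.
- If $\ell_c=0$, take $\beta_c=\tau^{-\kappa_c-1}$ and $a_c=0$.

In all cases $|a_c|\le\kappa_c+1$ and $\operatorname{val}\beta_c\ge-\kappa_c-1$. If $m_c=0$, the disc is $\{\operatorname{val}w\ge0\}$.

Put $\kappa=\sum_{m_c>0}(\kappa_c+1)\le5nd+2M$. The Chinese remainder theorem gives $B_1\in\mathbf C(x)$ of degree at most $2\kappa$ with $\operatorname{val}(B_1-\beta_c)\ge a_c$ for all finite $c$. Then
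$$y'=(w-B_1)\prod_{c\in\mathbf C}(x-c)^{-a_c}$$
satisfies $\deg_Cy'\le d+3n\kappa=O((b+n)^3)$.

The function $y'$ is regular on $C$ and has a pole at each place at infinity where $x$ is finite. So $(x,y')$ is proper. If $\ell_c\ge2$, then $y'=Ay+B$ with $A$ a unit and $B$ regular at $c$. If $\ell_c=1$, then $x-c$ is a local parameter at the only point of $C$ over $c$. So $(x,y')$ is an injective immersion. Q.E.D.

**Lemma (6.3).** *A smooth plane curve has a closed plane embedding in which one coordinate has degree $O((b+1)^3)$.*

*Proof.* Take $h$ from Theorem (4.1). In type I there is nothing to prove. If $n=\deg_Ch=0$, then $C$ is $\mathbf C$ or $\mathbf C^*$. So assume type II and $n\ge1$, and take $w$ from Proposition (5.2).

For $\xi\in R$, define the weight vector
$$\omega(\xi)=(\operatorname{ord}_\xi h,\operatorname{ord}_\xi z)=(\operatorname{ord}_\xi x)\,e_1+(\operatorname{ord}_\xi v)\,e_2,\qquad e_1=(p,r),\quad e_2=(q,s).$$
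We have $x=h^sz^{-q}$ and $v=h^{-r}z^p$. Multiplying $z$ by a power of $h$, we may assume $|r/p|\le1$, and so $|s/q|\le2$.

We will use the following observation when $l\ge1$. Suppose a birational map of the $(x,v)$-plane is a local isomorphism at $(0,P(0))$ and multiplies $x$ and $v$ by units there. It carries the ideal $(x^l,v-P(x))$ to an ideal $(x^l,v-P_1(x))$ of the same form. It therefore lifts to an isomorphism between neighbourhoods of the lines $x=0$ in the $(x,y)$-planes built with $P$ and with $P_1$. We make this change of $P$ tacitly.

**First step: the degree of $z$.** At a point of $C$, the vector $\omega$ is a multiple of $e_1$ or of $e_2$, unless $l=0$ and the point is the origin. There it is $e_1+je_2$ or $je_1+e_2$, because $C$ is smooth. In every case
$$|\operatorname{ord}z|\le2|\operatorname{ord}h|+1,$$
so the corresponding roots satisfy $|\operatorname{val}z_i|\le3$.

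Let $a_c$ be the order at $c\in\mathbf P^1$ of $z/w\in\mathbf C(h)$, and put $N_c=4+\max_i|\operatorname{val}w_i|$. Suppose that $a_c>N_c$ and $a_{c'}<-N_{c'}$. Then no point of $C$ lies over $c$ or $c'$. Replace $z$ by $U(h)z$, where $U$ has divisor $[c']-[c]$. This replaces $(x,v)$ by $(xU^{-q},vU^p)$.

The result is again a closed embedding of $C$, for the following reasons.

- Away from the two fibres and a possible base point at the origin, the change is an isomorphism of the ambient surfaces.
- On every branch not over $c$ or $c'$, the orders of $x$ and $v$ are unchanged. This takes care of the origin.
- On the branches over $c$ and $c'$, we have $|\operatorname{ord}z|>2|\operatorname{ord}h|$ before and after the change, and $\operatorname{ord}z$ keeps its sign. So $\operatorname{ord}x$ and $\operatorname{ord}v$ are non-zero and keep their signs. Such a branch is at finite distance exactly when $l=0$ and both orders are positive. These branches therefore stay at infinity.

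Each such change lowers $\sum|a_c|$. After finitely many changes, either all $a_c\le N_c$ or all $a_c\ge-N_c$. Now $\sum a_c=0$, and $a_c\ne0$ only at heavy values. Hence $\sum|a_c|=O(b+1)$ and $\deg_Cz=O((b+1)^2)$.

**Second step: the basis $e_1,e_2$.** Put $d=1+\deg_Cz$, and use the norm $\|(\alpha,\beta)\|=d|\alpha|+n|\beta|$. Put $N=2nd=O((b+1)^3)$. Then
$$\|\omega(\xi)\|\le N,\qquad\deg_Cx\le\|e_2\|,\qquad\deg_Cv\le\|e_1\| .$$
We are done if $\|e_2\|\le N$, or if $l=0$ and $\|e_1\|\le N$. So assume $\|e_2\|>N$. Then no $\omega(\xi)$ is a non-zero multiple of $e_2$. Three cases remain.

(a) *$l\ge1$ and $\|e_1\|\le N$.* Then $v$ does not vanish on $C$. Choose $j$ with $|q+jp|\le|p|$; then $\|e_2+je_1\|\le\|e_1\|+n\le2N$. Increasing $j$ if necessary, we may assume
$$N<\|e_2+je_1\|\le2N .$$
Replace $x$ by $xv^{-j}$. This is an automorphism of $\{v\ne0\}$, and it replaces $e_2$ by $e_2+je_1$. No $\omega(\xi)$ is a positive multiple of this vector, so no branch tends to the curve $v=0$. The new embedding is therefore closed, and its first coordinate has degree at most $2N$.

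(b) *$\|e_1\|>N$ and $C\subset\Omega$.* Then $C$ is closed in the torus $\Omega$. Take the two monomials in $h,z$ dual to the basis $(1,d),(1,d+1)$. The cone of this basis contains no non-zero $\omega(\xi)$. So these monomials give a closed embedding in $\mathbf C^2$, and they have degree $O(N)$.

(c) *$\|e_1\|>N$ and $C\not\subset\Omega$.* Then $l=0$, and $C$ meets the axes only at the origin. By symmetry, assume that the weight vector there is $\omega_0=e_1+je_2$. The functions $x$ and $y/x^j$ are regular on $C$ and generate its coordinate ring. Moreover $\deg_C(y/x^j)\le\|\omega_0\|\le N$. Q.E.D.

*Proof of Theorem (6.1).* Assertion (1) follows from Lemmas (6.3) and (6.2).

For (2), we follow these proofs under the additional hypothesis. The pencil $h$ is not constant on $C$. In type II, every fibre of $h$ which meets the plane also meets $C$ away from the base point. So the first step of Lemma (6.3) changes nothing. The curve $v=0$ meets $C$ at a point with $x\ne0$, so $\|e_2\|\le N$. In both types, therefore, a coordinate $x$ of the given plane has degree $O((b+1)^3)$ on $C$.

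Every line $x=c$ meets $C$ in at least two points. So in Lemma (6.2) we have $\ell_c\ge2$ for all $c$. Then $y'=Ay+B$ with $A\in\mathbf C^*$ and $B\in\mathbf C[x]$, and $(x,y')$ is an automorphism. Q.E.D.

**Corollary (6.4).** (1) *For $k\ge1$ and $2g-2+k>0$, the pointed curves $(R,\xi_1,\dots,\xi_k)$ for which $R-\{\xi_1,\dots,\xi_k\}$ has a closed embedding in $\mathbf C^2$ form a constructible subset of $M_{g,k}$.*

(2) *There is an algorithm which decides whether a smooth irreducible affine curve over $\bar{\mathbf Q}$ has a closed embedding in the plane.*

*Proof.* Let $D$ be the degree bound of Theorem (6.1) for $b=2g+k-1$.

(1) Consider the smooth irreducible affine plane curves of degree at most $D$, with genus $g$ and $k$ places at infinity. After stratification and finite base change, they form finitely many algebraic families of pointed curves. Their image in $M_{g,k}$ is constructible by Chevalley's theorem.

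(2) It suffices to look for $x$ and $y$ in the finite-dimensional space $H^0(R,D\sum\xi_i)$. We require that $(x,y)$ be an injective immersion on the affine curve, with a pole at each $\xi_i$. The existence of such a pair is a first-order statement over an algebraically closed field, and is decided by elimination of quantifiers. Q.E.D.

**Remark (6.5).** The algorithm uses the absolute constant of Theorem (6.1). The constants left uncomputed in this paper enter through Lemma (4.2) and the boundedness arguments of §4. The estimates of §§3, 5 and 6 are effective.
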